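\documentclass[11pt,twoside]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\def\eps{\varepsilon}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\Pr{{\mathbb P}}

\title{On the sets $A:A+A$ and $AA+A$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
 Annotation.
\end{center}

{\it \small
We prove that $|A:A+A|\gg |A|^{5/3}$ for every finite set $A$ of nonzero complex numbers, and that $|AA+A|\gg |A|^{8/5}$ for every finite set of reals. The previous exponents in Balog's problem were $3/2+1/26$ and $3/2+3/170$. The main tools are the product formula and the positivity of logarithmic energy.
}

\section{Introduction}

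For a finite set $A\subset\C\setminus\{0\}$ put
$$
AA+A=\{bc+a : a,b,c\in A\},\qquad A:A+A=\{b/c+a : a,b,c\in A\}.
$$
The sum--product principle of Erd\H{o}s and Szemer\'edi \cite{ES} predicts that both sets are much larger than $A$. For real $A$ the Szemer\'edi--Trotter theorem shows that they have $\gg|A|^{3/2}$ elements, and for a geometric progression they have $O(|A|^2)$ elements. Balog \cite{Balog} conjectured that $AA+A$ always grows quadratically.

Shkredov \cite{Sh} passed the threshold $3/2$ for $A:A+A$, obtaining the exponent $3/2+1/82-o(1)$. He also passed it for $AA+A$ under the assumption $|A:A|\ll|AA|$. This assumption was removed in \cite{RRSS}; see also \cite{RW}. The best bounds we know of are due to Roche--Newton \cite{RN} and to Stevens and Warren \cite{SW}, respectively.

\begin{theorem}
For a finite set $A$ of positive reals,
$$
|A:A+A|\ge |A|^{\frac32+\frac1{26}-o(1)},\qquad |AA+A|\ge |A|^{\frac32+\frac3{170}-o(1)} .
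$$
\end{theorem}

In the other direction, Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} disproved the sum--product conjecture over $\R$. Roche--Newton, Schildkraut and Warren \cite{RSW} then used the same sets to get $|AA+A|\le|A|^{2-c}$ with an absolute $c>0$. So Balog's question has become the problem of finding the true exponents. Our main result is the following.

\begin{theorem}\label{t:main}
For every finite set $A\subset\C\setminus\{0\}$,
\begin{equation}\label{f:main1}
|A:A+A|\gg|A|^{5/3}.
\end{equation}
For every finite set $A\subset\R$,
\begin{equation}\label{f:main2}
|AA+A|\gg|A|^{8/5}.
\end{equation}
\end{theorem}

There are no logarithmic losses. We do not decide whether $A:A+A$ always grows quadratically. Corollary \ref{c:ends} shows that it does at both multiplicative extremes, that is, when $|A:A|\ll|A|$ and when the multiplicative energy of $A$ is $O(|A|^2)$.

Let us describe the argument. Suppose that a typical ratio $x=b/c$ has about $\tau$ representations. The key step is to show that the two numbers
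$$
x+a,\qquad x^{-1}+a',
$$
both of which lie in $A:A+A$, determine $(x,a,a')$ with probability bounded from below. This gives $|A:A+A|^2\gg|A|^4/\tau$. A second argument of the same kind gives $|A:A+A|\gg|A|\tau$, and (\ref{f:main1}) follows.

For the key step we move $A$ into a number field and work at each place. Each of the two sums suggests a distribution for the unknown $x$, and we compare the true conditional distribution of $x$ with the average of these two. The interaction between the two suggestions is governed by a binary quadratic form in $(b,c)$. Its two linear factors supply enough energy to make two independent solutions $x,x^*$ too close, on average over all places, for the product formula to hold. Hence $x=x^*$ quite often. The set $AA$ is not invariant under inversion, so for (\ref{f:main2}) we replace this step by a weaker one that uses the order of $\R$.

The idea of passing to a number field and comparing a fibre with the whole set at all places comes from OpenAI's proof of the weak pinned distance theorem \cite{OAI}. Positivity of the local energy is a standard tool in the equidistribution theory of points of small height; see \cite{BR,FRL}. We prove the form of it that we need.

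\section{Notation}

Logarithms are natural, and the constants in $\ll$, $\gg$, $O(\cdot)$ are absolute unless a subscript says otherwise. We write $|z|_+=\max(1,|z|)$. The multiplicative energy $\mathsf E^\times(A)$ is the number of solutions of $b/c=b'/c'$ in $A$.

Let $K$ be a number field. For a place $v$ of $K$ let $|\cdot|_v$ extend the usual real or $p$--adic absolute value of $\Q$. Put $\iota_v=1$ if $v$ is infinite and $\iota_v=0$ otherwise. We abbreviate
$$
\int f_v:=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\,f_v .
$$
Then $\int\iota_v=1$, and the \emph{product formula} says that $\int\log|z|_v=0$ for $z\in K^*$. The \emph{height} $h(z)=\int\log\max(1,|z|_v)$ satisfies (see \cite[Chapter 1]{BG})
$$
h(zz')\le h(z)+h(z'),\qquad h(z\pm z')\le h(z)+h(z')+1,
$$
and $h(1/z)=h(z)=\frac12\int\big|\log|z|_v\big|$ for $z\neq0$.

If $x\ne x^*$ are in $K^*$, $u=x-x^*$ and $u'=1/x-1/x^*$, then $x^2-ux+u/u'=0$. Hence $|x|\le2^{\iota_v}|u|_+|u/u'|_+$ at every place, and
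\begin{equation}\label{f:root}
h(x)\le 2h(u)+h(u')+1 .
\end{equation}

The Szemer\'edi--Trotter theorem \cite{ST} states that $m$ points and $n$ lines in $\R^2$ have $O((mn)^{2/3}+m+n)$ incidences.

We will also need to choose a random pair from a given graph so that its two entries are almost independent. A symmetric probability measure $\pi$ on $V\times V$, where $V$ is finite, with marginal $\mu$ is called \emph{$\eta$--mixing} if $\pi(b,c)\le16\mu(b)\mu(c)$ for all $b,c$, and
$$
|\mathrm{Cov}_\pi(f(b),g(c))|\le\eta\,(\mathrm{Var}_\mu f\cdot\mathrm{Var}_\mu g)^{1/2}
$$
for all $f,g:V\to\R$.

\begin{lemma}\label{l:mixing}
Let $\eta>0$, and let $V\times V$ be partitioned into two symmetric sets. Then one of them supports an $\eta$--mixing measure with $\max\mu\ll_\eta1/|V|$.
\end{lemma}
\begin{proof}
We may assume that $|V|$ is large, since otherwise a point mass on the diagonal will do. Let $\theta$ be small in terms of $\eta$. Conlon and Fox \cite[Section 5.2]{CF} proved that every graph on $V$ has a vertex set $U$ with $|U|\gg_\theta|V|$ such that the pair $(U,U)$ is $\theta$--regular. Apply this to one of our two sets; the conclusion then holds for both, and loops are negligible. Let $G$ be one whose density $\alpha$ on $U\times U$ is at least $1/2$. The $U\times U$ matrix $1_G-\alpha$ has cut norm $O(\theta)|U|^2$, so by the usual count of four--cycles its operator norm is $O(\theta^{1/4})|U|$.

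Delete the $O(\theta)|U|$ vertices of degree less than $|U|/3$. In the remaining set $U'$ all degrees are at least $|U|/4$. Let $\pi$ be uniform on the $M$ pairs of $G\cap(U'\times U')$. Then $\pi\le16\mu\times\mu$, and $\mu\asymp1/|U|$ on $U'$. With norms in $L^2(\mu)$,
$$
\E_\pi f(b)g(c)=\frac\alpha M\sum_{U'}f\sum_{U'}g+O(\theta^{1/4})\|f\|\|g\| .
$$
If $\E_\mu f=0$, the choice $g=1$ gives $\sum_{U'}f=O(\theta^{1/4})|U|\|f\|$. Substituting this back, we get $\E_\pi f(b)g(c)=O(\theta^{1/4})\|f\|\|g\|$ for every $g$.
\end{proof}

\section{Preliminaries}

Fix a place $v$, which we drop from the notation. Let $\Omega$ be an algebraically closed valued extension of $(K,|\cdot|_v)$ in which every positive real is an absolute value. At an infinite place we take $\Omega=\C$. We write $\|(z_1,\dots,z_k)\|$ for $\max|z_i|$ at a finite place and for $(\sum|z_i|^2)^{1/2}$ at an infinite one. An entry may be given just by its absolute value.

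\begin{definition}
A \emph{disc} is a pair $P=(P_1,P_2)$ of linearly independent vectors in $\Omega^2$. For two discs put
$$
[P,Q]=\big\|(\det(P_i,Q_j))_{i,j=1,2}\big\| .
$$
The \emph{standard disc} with centre $z$ and radius $r\ne0$ is $\langle z;r\rangle=((z,1),(r,0))$.
\end{definition}

Thus $[\langle z;r\rangle,\langle z';r'\rangle]=\|(z-z',r,r')\|$. We use the same formula for the degenerate disc $O=\langle0;0\rangle$. For $t\in\R$ put
$$
k_t(P,Q)=\begin{cases}1_{[P,Q]\le e^t}, & v\text{ finite},\\ \exp(-e^{-2t}[P,Q]^2), & v\text{ infinite}.\end{cases}
$$

\begin{lemma}\label{l:energy}
Let $m$ be a finitely supported real function on discs with $\sum m(P)=0$. Then
$$
I(m):=-\sum_{P,Q}m(P)m(Q)\log[P,Q]\ge0 .
$$
If all the discs are standard, then $I(m)\ge\int_\R\big(\sum_Pm(P)k_t(P,O)\big)^2dt$.
\end{lemma}
\begin{proof}
The kernel $k_t$ is positive semidefinite on the standard discs together with $O$. At a finite place it is the indicator of a symmetric transitive relation. At an infinite place it is a Gaussian kernel times a positive kernel of rank one. In both cases $\log[P,Q]$ differs from $\int_\R(1_{t>0}-k_t(P,Q))\,dt$ by a constant. Hence
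$$
I(m)=\int_\R\sum_{P,Q}m(P)m(Q)k_t(P,Q)\,dt .
$$
Since $k_t(O,O)=1$, the Cauchy--Schwarz inequality gives the second claim.

A general disc, viewed as a matrix with columns $P_1,P_2$, becomes standard after multiplication on the right by a unitary matrix (at a finite place, by a matrix invertible over the valuation ring) and by a scalar. The first operation does not change $[P,\cdot]$. The second adds a constant to $\log[P,\cdot]$, which does not change $I(m)$.
\end{proof}

Now let $\pi$ be an $\eta$--mixing measure on pairs from $K^*$, with marginal $\mu$. For independent $a,a'$ with law $\mu$ define
$$
w=\iota+\E\big|\log|a|\big|+\E\,1_{a\ne a'}\big|\log|a-a'|\big|,\qquad
\lambda(r)=\E\log\|(a-a',r,r)\| .
$$
Put $\psi(\ell)=\ell^2/(|\ell|+w)$, with $\psi(0)=0$. The next lemma says that a dilation moves $\mu$ away from itself.

\begin{lemma}\label{l:dilate}
Let $(b,c)$ have law $\pi$, let $p,\rho\in\Omega^*$ with $|\rho|\le1$, and put $\ell=\log|p|$. Then, for an absolute constant $\gamma>0$,
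$$
\E\log\|(b-pc,\rho,p\rho)\|\ge\lambda(\rho)+\frac\ell2+\gamma\psi(\ell)-O\big(\eta(w+\log|1/\rho|)\big).
$$
\end{lemma}
\begin{proof}
Put $P_b=\langle b;\rho\rangle$ and $Q_c=\langle pc;p\rho\rangle$, so that the left side is $\E\log[P_b,Q_c]$.

First let $b,c$ be independent with law $\mu$. Lemma \ref{l:energy}, applied to the difference of the laws of $P_b$ and $Q_c$, gives
$$
2\E\log[P_b,Q_c]-2\lambda(\rho)-\ell\ge\int_\R(F(t)-F(t-\ell))^2dt,
$$
where $F(t)=\E k_t(P_b,O)$. Here $F$ is the distribution function of a variable $Y$ equal to $\log\|(b,\rho)\|$ plus, at an infinite place, an independent variable with distribution function $\exp(-e^{-2t})$. So $\E|Y|\le Cw$ with $C$ absolute. The number $|F(t)-F(t-\ell)|$ is the probability that $t$ lies between $Y$ and $Y+\ell$. By Markov's inequality its integral over $|t|\le|\ell|+2Cw$ is at least $|\ell|/2$. By Cauchy--Schwarz the integral of its square is $\gg\psi(\ell)$.

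It remains to replace $\mu\times\mu$ by $\pi$. By Lemma \ref{l:energy} and Schoenberg's theorem \cite{Sch} there is a map $\phi$ into a real Hilbert space with
$$
\log[P,Q]=\|\phi(P)-\phi(Q)\|^2+\tfrac12\log[P,P]+\tfrac12\log[Q,Q].
$$
Both $\phi(P_b)$ and $\phi(Q_c)$ have total variance
$$
\tfrac12\big(\lambda(\rho)-\log\|(\rho,\rho)\|\big)\ll w+\log|1/\rho| .
$$
The two measures have the same marginals, so only the expected inner product of $\phi(P_b)$ and $\phi(Q_c)$ changes. By the mixing property in each coordinate, it changes by at most $\eta$ times this variance.
\end{proof}

Sets of very small height will be handled by the following fact, which is in the spirit of the Zhang--Zagier inequality \cite{Z}.

\begin{lemma}\label{l:small}
There is an absolute $c_0>0$ with the following property. If $z_1,\dots,z_4\in K^*$ have heights at most $2c_0$ and $z_1+z_2=z_3+z_4\neq0$, then $\{z_1,z_2\}=\{z_3,z_4\}$.
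\end{lemma}
\begin{proof}
Suppose not. Then $y=(z_1+z_2)(z_1z_2-z_3z_4)\ne0$. For complex numbers of modulus one with $z_1+z_2=z_3+z_4$ this expression vanishes, as one sees by conjugating the equation. By compactness there is an absolute $\theta>0$ such that $|y|_v\le1/100$ at every infinite place where all $|\log|z_i|_v|\le\theta$. The other infinite places have total weight at most $16c_0/\theta$, which we may take to be at most $1/2$. At every place $|y|\le4^{\iota}\prod|z_i|_+^3$. Therefore
$$
0=\int\log|y|_v\le24c_0+\tfrac12\log4-\tfrac12\log100,
$$
which is false for small $c_0$.
\end{proof}

\section{The proof of the main results}

We begin with numbers of comparable heights. Put $c_1=c_0/(100(1+c_0))$. Let $\eps>0$ be a sufficiently small absolute constant, and set
$$
k=\lceil4/\eps\rceil,\qquad T_1=20^k/\eps,\qquad\eta=\eps/T_1 .
$$
Up to the end of the proof of Proposition \ref{p:rich}, implied constants do not depend on $\eps$, and $\pi$ is an $\eta$--mixing measure on pairs from $K^*$ whose marginal $\mu$ satisfies, for some $H\ge1$,
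\begin{equation}\label{f:setting}
\max\mu\le\eta,\qquad c_1H\le h(a)\le H\quad\text{for all } a\in\operatorname{supp}\mu .
\end{equation}
Then $\int w_v\le9H$. By Cauchy--Schwarz, any random variables $\ell_v$ satisfy
\begin{equation}\label{f:gain}
\int\E|\ell_v|\gg H\quad\Longrightarrow\quad\int\E\psi_v(\ell_v)\gg H .
\end{equation}

\emph{The radii.} For $t\ge0$ let $\Lambda(t)=\int\lambda_v(r_v)$, where $|r_v|=e^{-tw_v}$. This function is nonincreasing and $\Lambda(t)\le3H$. The product formula, applied when $a\ne a'$, gives $\Lambda(t)\ge-9tH\,\Pr(a=a')\ge-H$ for $t\le2T_1$. So one of the numbers $T=20^j/\eps$, $0\le j<k$, satisfies $\Lambda(2T)-\Lambda(40T)\le\eps H$. Fix this $T$, and note that $1/T\le\eps$ and $\eta T\le\eps$. At each place put
$$
R=e^{Tw},\qquad\text{and choose }r,\rho\in\Omega\text{ with }|r|=R^{-2},\quad|\rho|=R^{-40}.
$$
Thus
\begin{equation}\label{f:scales}
\int\big(\lambda(r)-\lambda(\rho)\big)\le\eps H,
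\end{equation}
and the error term in Lemma \ref{l:dilate} is $O(\eps w)$. At an infinite place $R\ge e^{1/\eps}$, so a factor $R$ absorbs any absolute constant coming from the triangle inequality. At a finite place there are no such constants. In both cases $\iota/R\le\eps w$.

\emph{Exceptional values.} Call a positive number \emph{tame} if it lies in $[1/R,R]$, and \emph{wild} otherwise. For $n\le4$ put $Z(t_1,\dots,t_n)=\sum|\log t_i|$ if at least two of the $t_i$ are wild, and $Z(t_1,\dots,t_n)=0$ otherwise. Suppose that the $t_i$ are random, that $\E|\log t_i|\le w$, and that the law of each pair is at most $16$ times the product of its marginals. Each $t_i$ is wild with probability at most $\eps$, so
\begin{equation}\label{f:Z}
\E Z\le\sum_{i\neq j}\E\,|\log t_i|\,1_{t_j\text{ wild}}\ll\eps w .
\end{equation}

The following proposition is the key step described in the introduction.

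\begin{proposition}\label{p:poor}
Let $(b,c)$, $a$, $a'$ be independent, with laws $\pi,\mu,\mu$. Put
$$
x=b/c,\qquad s=x+a,\qquad s'=x^{-1}+a' .
$$
Let $(x^*,a^*,a'^*)$ be a conditionally independent copy of $(x,a,a')$ given $(s,s')$. Then $\Pr(x=x^*)\ge\eta$.
\end{proposition}
\begin{proof}
Suppose that $\Pr(x=x^*)<\eta$. Let $\tilde a,\tilde a'$ be further independent variables with law $\mu$, and put $d=a-\tilde a$, $d'=a'-\tilde a'$. In the first three steps the place is fixed.

\smallskip
\emph{Step 1: two guesses for $x$.} Consider the random discs
$$
X=\langle x;\xi\rangle,\qquad G=\langle s-\tilde a;r\rangle,\qquad G'=\big((1,s'-\tilde a'),(0,r)\big),
$$
where $\xi=\xi(x)$ has absolute value $|r|^2\min(1,|x|^2)$. Define $X^*$ from $x^*$ in the same way. Given $(s,s')$, apply Lemma \ref{l:energy} to the law of $X$ minus the average of the laws of $G$ and $G'$. For two conditionally independent copies of $G$, or of $G'$, the mean of $\log[\cdot,\cdot]$ is $\lambda(r)$. Averaging over $(s,s')$, we get
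$$
\E\log[X,X^*]\le\E\log[X,G]+\E\log[X,G']-\tfrac12\lambda(r)-\tfrac12\E\log[G,G'].
$$
Here $[X,G]=\|(d,\xi,r)\|\le\|(d,r,r)\|$. Since $|\xi/x|$ and $|\xi/x^2|$ are at most $|r|^2$, we also have
$$
[X,G']=\|(xd',xr,\xi(x^{-1}+d'),\xi r)\|\le(1+\iota/R)\,|x|\,\|(d',r,r)\| .
$$
Finally $\E\log|x|=0$, because $b$ and $c$ have the same law. Hence
\begin{equation}\label{f:step1}
\E\log[X,X^*]\le\tfrac32\lambda(r)-\tfrac12\E\log[G,G']+O(\eps w).
\end{equation}

\smallskip
\emph{Step 2: a quadratic form.} Put $q=d$ if $|d|\ge|r|$ and $q=r$ otherwise, and define $q'$ from $d'$ likewise. Let
$$
\Phi=\big\|\big((x+q)(x^{-1}+q')-1,\ r(x+q),\ r(x^{-1}+q'),\ r^2\big)\big\| .
$$
With $d,d'$ in place of $q,q'$ this is exactly $[G,G']$. Passing from $d$ to $q$ adds to the first vector of $G$ a multiple of the second, with a coefficient of absolute value at most $2^\iota$. The same holds for $G'$.

So at a finite place $\Phi=[G,G']$ and $|q|=\|(d,r,r)\|$. At an infinite place these equalities hold up to bounded factors. They hold up to a factor $1+1/R$ when $|d|,|d'|\ge1/R$, an event of probability $1-O(\eps)$. Thus
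\begin{equation}\label{f:q}
\E\log[G,G']\ge\E\log\Phi-O(\eps w),\qquad\E\log|q|\ge\lambda(r)-O(\eps w).
\end{equation}

The first entry of $\Phi$, multiplied by $bc$, is
$$
\Psi=q'b^2+qq'bc+qc^2=q'(b-p_1c)(b-p_2c).
$$
Here $p_1,p_2\in\Omega^*$ depend only on $q,q'$, and
\begin{equation}\label{f:vieta}
p_1+p_2=-q,\qquad p_1p_2=q/q' .
\end{equation}
Put
$$
\Theta=|q'|\prod_{i=1}^2\|(b-p_ic,\rho,p_i\rho)\|,\qquad\ell=\max_i\big|\log|p_i|\big| .
$$
The pair $(b,c)$ is independent of $(q,q')$, so Lemma \ref{l:dilate} applies to each factor. Since $\E\log|p_1p_2|=0$, we obtain
\begin{equation}\label{f:step2}
\E\log\Theta\ge\lambda(r)+2\lambda(\rho)+\gamma\E\psi(\ell)-O(\eps w).
\end{equation}

\smallskip
\emph{Step 3: comparing $\Theta$ with $\Phi$.} Put $Z=Z(|b|,|c|,|q|_+,|q'|_+)$. We claim that
\begin{equation}\label{f:step3}
\log\Theta\le\log(|bc|\Phi)+Z+\iota/R .
\end{equation}
Gauss's lemma, or Landau's inequality at an infinite place, gives $|q'||p_1|_+|p_2|_+\le\|(q',qq',q)\|$. Expanding the product in $\Theta$, we find that
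$$
\Theta\le\|(\Psi,y)\|,\qquad\text{where}\quad y=R^{-39}|q|_+|q'|_+\max(1,|b|,|c|).
$$
As $|\Psi|\le|bc|\Phi$, it is enough to prove that $y/(|bc|\Phi)\le e^Z/R$. We use the inequalities
$$
\Phi\ge R^{-4}\max(|x+q|_+,|x^{-1}+q'|_+),\qquad|z+z'|_+\ge\frac{|z|_+}{R|z'|_+}.
$$

If at least two of $|b|,|c|,|q|_+,|q'|_+$ are wild, then $\Phi\ge R^{-4}$ gives
$$
y/(|bc|\Phi)\le R^{-35}|q|_+|q'|_+|1/b|_+|1/c|_+\le R^{-35}e^Z .
$$
If $|b|,|c|,|q'|_+$ are tame, then $|x|_+\le R^2$ and $\Phi\ge R^{-7}|q|_+$, so $y/(|bc|\Phi)\le R^{-28}$. If $|c|,|q|_+,|q'|_+$ are tame, then $\Phi\ge R^{-6}|c/b|_+$. Hence $|bc|\Phi\ge R^{-8}\max(1,|b|,|c|)$ and $y/(|bc|\Phi)\le R^{-29}$. The other two cases follow by exchanging $(b,q)$ with $(c,q')$. This proves (\ref{f:step3}).

Combining (\ref{f:Z}), (\ref{f:step1}), (\ref{f:q}), (\ref{f:step2}) and (\ref{f:step3}), we arrive at the local inequality
\begin{equation}\label{f:local}
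\E\log[X,X^*]\le\E\log|a|+\lambda(r)-\lambda(\rho)-\tfrac\gamma2\E\psi(\ell)+O(\eps w).
\end{equation}

\smallskip
\emph{Step 4: the gain.} We show that $J:=\int\E\ell_v\gg H$.

At an infinite place take four independent points with law $\mu$. With probability at least $1/2$ all six distances between them are at least $1/R$. Among four distinct points of the plane, the largest distance is at least $\sqrt2$ times the smallest. Modify each of the six differences as in Step 2, so that it has the law of $q$, and compare it with an independent $q'$. This gives $6\,\E|\log|q/q'||\ge\frac14\log2$. By (\ref{f:vieta}) we have $2\ell\ge|\log|q/q'||$, so $J\gg1$.

Again by (\ref{f:vieta}), $\log|d|_+=\log|q|_+\le\ell+\iota$ at every place. Therefore $\E h(d)\le J+1\ll J$. If $z,z'$ are any two variables with law $\mu$, dependent or not, we can insert an independent third one and get
$$
\E h(z-z')\le2\E h(d)+1\ll J .
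$$
With probability at least $1/2$ we have $x\ne x^*$ and $b\ne c$. In that case
$$
c=\frac{b-c}{x-1},\qquad x-x^*=a^*-a,\qquad\frac1x-\frac1{x^*}=a'^*-a',
$$
and (\ref{f:root}) gives
$$
c_1H\le h(c)\le h(b-c)+2h(a^*-a)+h(a'^*-a')+2 .
$$
Taking expectations, we get $H\ll J$.

\smallskip
\emph{Step 5: the product formula.} If $x\ne x^*$, then $\int\log[X,X^*]\ge\int\log|x-x^*|=0$. If $x=x^*$, then
$$
\int\log[X,X^*]\ge\int\log|\xi|\ge-36TH-2h(x)\ge-40TH .
$$
So the integral of the left side of (\ref{f:local}) is at least $-40\eta TH\ge-40\eps H$. On the right side $\int\E\log|a|=0$. Using (\ref{f:scales}), we conclude that $\int\E\psi(\ell)\ll\eps H$. For small $\eps$ this contradicts Step 4 and (\ref{f:gain}).
\end{proof}

The second proposition is useful when ratios have many representations.

\begin{proposition}\label{p:rich}
Let $(b,a)$ have law $\pi$, and let $(\tilde b,\tilde a)$ be a conditionally independent copy of it given the ratio $b/a$. Let $c$ be independent of these, with law $\mu$. Fix a sign and put
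$$
\kappa=c^{\pm1},\qquad s=\kappa b+a .
$$
Let $(b^*,a^*,\tilde b^*)$ be a conditionally independent copy of $(b,a,\tilde b)$ given $(c,\tilde a,s)$. Then $\Pr(a=a^*)\ge\eta$.
\end{proposition}
\begin{proof}
At each place put
$$
U=\|(s,\rho,\kappa\rho)\|,\qquad W=\|(\tilde b-\tilde b^*,r,r)\| .
$$
Use Lemma \ref{l:dilate} with $p=-\kappa$. We have $\int\log|\kappa|=0$ and $\int|\log|\kappa||=2h(c)\gg H$. So by (\ref{f:gain}) there is $c_2>0$, independent of $\eps$, with
\begin{equation}\label{f:U}
\int\E\log U\ge\int\lambda(\rho)+c_2H-O(\eps H).
\end{equation}
Next apply Lemma \ref{l:energy} to the law of $\langle\tilde b;r\rangle$ given $(c,\tilde a,s)$, minus its unconditional law. After averaging this gives
\begin{equation}\label{f:W}
\E\log W\le\lambda(r).
\end{equation}

Put $Z=Z(|\kappa|,|b|,|a|)$, $Z^*=Z(|\kappa|,|b^*|,|a^*|)$ and $\tilde Z=Z(|\tilde b|,|\tilde a|)$. Estimate (\ref{f:Z}) applies to all three. We claim that if $a\ne a^*$, then
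\begin{equation}\label{f:claim}
\log U+\log\Big|\frac{\tilde a(a^*-a)}{\kappa aa^*}\Big|\le\log W+4Z+Z^*+\tilde Z+\iota/R .
\end{equation}
Indeed, $s(a^*-a)=\kappa(ba^*-b^*a)=\kappa aa^*(\tilde b-\tilde b^*)/\tilde a$. So the left side of (\ref{f:claim}) equals $\log\|(\tilde b-\tilde b^*,y)\|$, where
$$
y=|\rho|\cdot\|(1,1/\kappa)\|\cdot|\tilde a|\cdot|1/a-1/a^*| .
$$
If $|s|\ge R|\rho|\,\|(1,\kappa)\|$, then $y\le|\tilde b-\tilde b^*|/R$, and (\ref{f:claim}) follows.

Now suppose that $|s|<R|\rho|\,\|(1,\kappa)\|$. We check that
\begin{equation}\label{f:three}
\big|\log|\kappa|\big|,\ \big|\log|b|\big|,\ \big|\log|a|\big|\le3\log R+Z .
\end{equation}
If this fails, then two of $|\kappa|,|b|,|a|$ are tame and the third lies outside $[R^{-3},R^3]$. Then $|\kappa b/a|$ is wild, and therefore
$$
|s|\ge R^{-1}\max(|\kappa b|,|a|)\ge R^{-4}|\kappa|_+\ge R^{-5}\|(1,\kappa)\|,
$$
contrary to the assumption. The starred triple has the same $s$, so $|\log|a^*||\le3\log R+Z^*$. Also $\tilde a=\tilde ba/b$, so (\ref{f:three}) gives $|\log|\tilde a||\le7\log R+2Z+\tilde Z$. Altogether
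$$
y\le R^{-25}e^{4Z+Z^*+\tilde Z}\le|r|\,e^{4Z+Z^*+\tilde Z},
$$
which proves (\ref{f:claim}).

When we sum (\ref{f:claim}) over the places, the second term on the left vanishes by the product formula. If $a=a^*$ we use instead the trivial bounds $\int\log U\le4H$ and $\int\log W\ge-18TH$. Thus
$$
\int\E\log U\le\int\E\log W+O(\eps H)+22TH\,\Pr(a=a^*).
$$
If $\Pr(a=a^*)<\eta$, then (\ref{f:scales}), (\ref{f:U}) and (\ref{f:W}) give $c_2H\ll\eps H$. This is false for small $\eps$.
\end{proof}

From now on $\eps$ and $\eta$ are fixed absolute constants. The two propositions lead to a dichotomy for arbitrary sets.

\begin{theorem}\label{t:dich}
There is an absolute $\delta>0$ such that for every set $A\subset\C\setminus\{0\}$ of size $N$ and every $\tau>0$ at least one of the following holds.

\emph{(i)} At least $\delta N^2$ pairs in $A\times A$ have a ratio with more than $\tau$ representations, and
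$$
|AA+A|\gg N\tau,\qquad|A:A+A|\gg N\tau .
$$

\emph{(ii)} There is a set $\mathcal G\subseteq A\times A$ with $|\mathcal G|\ge\delta N^2$ in which each ratio occurs at most $\tau$ times, and
$$
|A:A+A|^2\gg N^4/\tau .
$$
\end{theorem}
\begin{proof}
We may assume that $N$ is large. Consider the $\Q$--algebra generated by the elements of $A$, their inverses, and the inverses of all nonzero differences within each of the sets $A$, $A:A$, $AA+A$, $A:A+A$. By the Nullstellensatz it has a homomorphism to $\overline\Q$. This homomorphism is injective on the four sets, so we may assume that $A\subset K^*$ for a number field $K$.

\smallskip
\emph{Small heights.} Suppose that $A_0=\{a\in A:h(a)\le c_0\}$ has at least $N/4$ elements. Fix $c\in A_0$ and $\kappa=c^{\pm1}$. By Lemma \ref{l:small}, a nonzero number has at most two representations as $\kappa b+a$ with $a,b\in A_0$. So $|AA+A|$ and $|A:A+A|$ are $\gg N^2$. If at least half of the pairs in $A\times A$ have a ratio with more than $\tau$ representations, then $\tau<N$ and (i) holds. Otherwise $\tau\ge1$ and (ii) holds.

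In the remaining cases $|A_0|<N/4$. Order $A\setminus A_0$ by increasing height and cut it into three consecutive parts $A_1,B,A_2$, each of size at least $N/5$. Let $H_1\ge c_0$ be the largest height in $A_1$, and put $H=100(1+H_1)$.

\smallskip
\emph{Separated heights.} Suppose that all heights in $A_2$ exceed $H$. Call a pair in $A_2\times A_1$ rich if its ratio occurs more than $\tau$ times in $A_2\times A_1$, and poor otherwise.

If at least half of the pairs are poor, let $\mathcal G$ be the set of poor pairs and $\Pi$ the set of their ratios. Then $|\Pi|\gg N^2/\tau$. The map $(x,a,a')\mapsto(x+a,x^{-1}+a')$ is injective on $\Pi\times A_1\times A_1$. Indeed, by (\ref{f:root}) a collision would give $h(x)\le6H_1+4$, and then some element of $A_2$ would have height at most $7H_1+4$. So (ii) holds.

Otherwise some $a_0\in A_2$ forms a rich pair with $\gg N$ elements $b_0\in A_1$. There are $\gg N\tau$ pairs $(a,b)\in A_2\times A_1$ whose ratio is one of these $a_0/b_0$. For each of them $a=ga_0$, where $g=b/b_0$ has height at most $2H_1$. Fix $c\in A_1$ and $\kappa=c^{\pm1}$. If two different such pairs had $\kappa b+a=\kappa b^*+a^*$, then $g\ne g^*$, and $a_0=\kappa(b^*-b)/(g-g^*)$ would have height at most $7H_1+2$. So the sums are distinct, and (i) holds.

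\smallskip
\emph{Comparable heights.} In the remaining case all heights in $B$ lie in $[H_1,H]\subseteq[c_1H,H]$. Now call a pair in $B\times B$ rich if its ratio occurs more than $\tau$ times in $B\times B$, and poor otherwise. Lemma \ref{l:mixing} gives an $\eta$--mixing measure $\pi$, supported on pairs of one kind, with $\max\mu\ll1/N$. Then (\ref{f:setting}) holds. Also $\max\pi\ll N^{-2}$, so the support of $\pi$ has $\gg N^2$ elements.

Suppose that the pairs are poor. In Proposition \ref{p:poor} each value of $(x,a,a')$ has probability $O(\tau/N^4)$, and $s,s'\in A:A+A$. Hence
$$
\eta\le\sum_{s,s'}\sum_x\frac{\Pr(x,s,s')^2}{\Pr(s,s')}\ll|A:A+A|^2\,\frac{\tau}{N^4},
$$
and (ii) holds with $\mathcal G=\operatorname{supp}\pi$.

Suppose that the pairs are rich, and use Proposition \ref{p:rich}. The ratio $b/a$ takes at most $N^2/\tau$ values; let $\nu$ be its law. The event $\nu(b/a)<\eta\tau/(2N^2)$ has probability at most $\eta/2$. Outside this event, the probability of a value of $(b,a)$ given $(c,\tilde a)$ is
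$$
\frac{\pi(\tilde ab/a,\tilde a)}{\mu(\tilde a)}\cdot\frac{\pi(b,a)}{\nu(b/a)}\ll\frac1{N\tau}.
$$
According to the sign, $s$ lies in $S=AA+A$ or in $S=A:A+A$. Note that $a=a^*$ forces $b=b^*$. Summing over $s$ as above for each $(c,\tilde a)$, we get $\eta/2\ll|S|/(N\tau)$. So (i) holds.
\end{proof}

For $AA+A$ we need a substitute for the bound in (ii). The proof counts pairs of nearby elements, a device used by Solymosi \cite{So} and in \cite{RSSS}. Its last step is the counting argument behind Ruzsa's triangle inequality.

\begin{proposition}\label{p:gaps}
Let $A\subset\R\setminus\{0\}$ have size $N$. Suppose that $\mathcal G\subseteq A\times A$ has size at least $\delta N^2$ and that each ratio occurs in $\mathcal G$ at most $\tau$ times. Then
$$
|AA+A|^4\gg_\delta N^7/\tau .
$$
\end{proposition}
\begin{proof}
Let $S=AA+A$, and assume that $N$ is large in terms of $\delta$. Put $\Delta=100|S|/(\delta N)$. Call two distinct elements of $S$ \emph{close} if their positions in the increasing enumeration of $S$ differ by at most $\Delta$. Let $F(z)$ be the number of close pairs of the form $(s,s+z)$. Then $\sum_zF(z)\le2\Delta|S|$.

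For $u>0$ let $B_u$ be the set of $b\in A$ whose successor in $A$ is $b+u$, and put $m_u=|B_u|$. We consider only $u$ with $m_u>0$, so that $\sum m_u=N-1$. For $b\in B_u$ and $c,a\in A$ call the triple $(b,c,a)$ \emph{short} if $cb+a$ and $cb+a+cu$ are close. For fixed $c,a$ the map $b\mapsto cb+a$ is monotone, so at most $|S|/\Delta=\delta N/100$ values of $b$ give triples that are not short.

Call $(c,u)$ \emph{good} if at least half of the pairs $(b,a)\in B_u\times A$ give short triples. For each $c$, the sum of $m_u$ over those $u$ for which $(c,u)$ is not good is at most $\delta N/50$.

Fix $u$ and a small $\theta>0$, and put $M=\theta N\sqrt{m_u}$. Let $C$ be the set of $c$ such that $(c,u)$ is good and $F(cu)<M$. For $c\in C$ the short triples give fewer than $M$ values $s=cb+a$. The corresponding lines $\{(b,a):cb+a=s\}$ number at most $|C|M$, and they have at least $|C|m_uN/2$ incidences with $B_u\times A$. By the Szemer\'edi--Trotter theorem,
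$$
|C|m_uN\ll(|C|Mm_uN)^{2/3}+|C|M+m_uN .
$$
For small $\theta$ the middle term is absorbed by the left side, and we get $|C|\ll\theta^2N+1$. Choose $\theta=\theta(\delta)$ so that $|C|\le\delta N/50$.

It follows that the sum of $m_u$ over all $(c,u)$ with $F(cu)<\theta N\sqrt{m_u}$ is at most $\delta N^2/25$. Therefore
$$
\sum_{(c,c')\in\mathcal G}\sum_uF(cu)F(c'u)\ge\theta^2N^2\Big(\delta N^2(N-1)-\frac{2\delta N^3}{25}\Big)\gg_\delta N^5 .
$$
A pair $(cu,c'u)$ determines $c/c'$, so it arises from at most $\tau$ triples $(c,c',u)$. Hence the left side is at most $\tau(2\Delta|S|)^2\ll_\delta\tau|S|^4/N^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $N=|A|$. For $\tau=N^{2/3}$ both alternatives of Theorem \ref{t:dich} give (\ref{f:main1}).

For (\ref{f:main2}) we may assume that $0\notin A$, and we take $\tau=N^{3/5}$. Alternative (i) gives $|AA+A|\gg N^{8/5}$ at once. In alternative (ii), Proposition \ref{p:gaps} gives $|AA+A|^4\gg N^{7-3/5}=N^{32/5}$.
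\end{proof}

Other choices of $\tau$ give quadratic growth at the two extremes.

\begin{corollary}\label{c:ends}
For every finite nonempty $A\subset\C\setminus\{0\}$,
$$
|A:A+A|\gg\frac{|A|^3}{\min\{|A:A|,\ \mathsf E^\times(A)^{1/2}\}},\qquad|AA+A|\gg\frac{|A|^3}{|A:A|}.
$$
\end{corollary}
\begin{proof}
Let $N=|A|$. For $\tau=\delta N^2/(2|A:A|)$ the set $\mathcal G$ in Theorem \ref{t:dich}(ii) cannot exist, so (i) holds. Alternative (i) always implies $\mathsf E^\times(A)>\delta N^2\tau$, so for $\tau=\mathsf E^\times(A)/(\delta N^2)$ alternative (ii) holds.
\end{proof}

\end{document}
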